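# $K$-amenability of coarse groupoids for spaces without expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Expanders produce non-compact ghost projections, and these prevent the coarse groupoid from being $K$-amenable. We show that there is no other obstruction: the coarse groupoid of a metric space $X$ with bounded geometry is $K$-amenable if and only if $X$ contains no expanders. In particular it is $K$-amenable when $X$ coarsely embeds into an $\ell^p$-space, which answers a question of Guo, Li and Wang. As consequences, maximal and reduced crossed products have the same $K$-theory for all coefficient algebras, and so do geometric and ghostly ideals, including those of the uniform Roe algebra.

## 1. Introduction

A ghost is an operator in a Roe algebra whose matrix entries tend to zero at infinity. On a sequence of expanders, the projection onto the constant functions is a non-compact ghost. Its $K$-theory class underlies the counterexamples of Higson, Lafforgue and Skandalis to the Baum–Connes conjecture [HLS].

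The standard tool for excluding such classes is $K$-amenability, introduced for groups by Cuntz [Cu] and Julg–Valette [JV], and for groupoids by Tu [Tu]. Let $X$ be a metric space with bounded geometry and $G(X)$ its coarse groupoid. If $X$ coarsely embeds into Hilbert space, then $G(X)$ is a-T-menable [STY], hence $K$-amenable [Tu]. For such spaces, maximal and reduced (uniform) Roe algebras have the same $K$-theory [SW], and so do geometric and ghostly ideals [FS, WZ, WFZ]. The first statement was extended to certain coarse fibrations in [GLWZ].

Wang, Xie, Yu and Zhu proved the coarse Baum–Connes conjecture for spaces that coarsely embed into $\ell^p$ [WXYZ]. Building on their work, Guo, Li and Wang obtained both comparison results for the Roe algebras of such spaces. They asked whether $G(X)$ is then $K$-amenable [GLW, Question 1.5(1)]. We answer this by determining exactly when $G(X)$ is $K$-amenable.

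We say that $X$ *contains expanders* if there are $R,h>0$ and finite sets $B_n\subseteq X$ with $|B_n|\to\infty$ such that
$$\#\{(x,y)\in A\times(B_n\setminus A): d(x,y)\le R\}\ge h|A|\qquad\text{for all }A\subseteq B_n,\ |A|\le |B_n|/2 .$$
This is equivalent to the existence of a weakly embedded expander (Remark 2.5).

**Theorem 1.1.** *For a metric space $X$ with bounded geometry, the following are equivalent.*

1. *$X$ contains no expanders.*
2. *$G(X)$ is $K$-amenable.*
3. *For every $G(X)$-$C^*$-algebra $\mathcal A$, the quotient map $\mathcal A\rtimes_{\max}G(X)\to\mathcal A\rtimes_rG(X)$ induces an isomorphism in $K$-theory.*

The main difficulty is absent for Roe algebras. The Bott–Dirac operators in [WXYZ, GLW] live on vector spaces whose dimensions grow along $X$. This is harmless there, because the Roe algebra contains matrices of all sizes at each point. A Kasparov cycle over $C(\beta X)$, however, must be approximable by operators of *uniformly bounded rank*. The same restriction applies to the uniform Roe algebra. We obtain this bound in three stages.

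*1. A random compact model.* Using random partitions, we map $X$ at random into a compact space. With high probability each point lands in a closed set on which no atomless measure is expanding (Proposition 3.3).

*2. A finite model.* Compactness gives a single finite set $Y$ and a Riemannian metric on $\mathbb R^Y$. This metric serves in place of a coarse embedding (Proposition 3.4).

*3. A Bott–Dirac operator.* We combine all the random maps into one vector field on $L^2(\Omega;\mathbb R^Y)$. At each point of $X$ it differs from the Euler field in only boundedly many coordinates. Its Bott–Dirac operator therefore has boundedly many small eigenvalues (Theorem 3.6).

The Fock space with slowly growing weights comes from Higson–Kasparov [HK], and its use in coarse geometry goes back to Yu [Yu]. Dual Dirac constructions on spaces of measures appear in Kasparov–Skandalis [KS]. Our minimax argument is in the spirit of Ostrovskii [Os] and Tessera [Te], and our use of random walks and Følner sets is in the spirit of Kun [Ku].

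**Corollary 1.2.** *If $X$ has bounded geometry and coarsely embeds into an $L^p$-space with $1\le p<\infty$, then $G(X)$ is $K$-amenable.*

The theorem also covers the relative expanders of Arzhantseva–Tessera [AT], which embed into no such space.

**Corollary 1.3.** *Let $X$ have bounded geometry and contain no expanders.*

1. *For every $G(X)$-$C^*$-algebra $\mathcal A$ and every invariant ideal $\mathcal I$, the inclusion*
$$\mathcal I\rtimes_rG(X)\hookrightarrow\ker\big(\mathcal A\rtimes_rG(X)\to(\mathcal A/\mathcal I)\rtimes_rG(X)\big)$$
*induces an isomorphism in $K$-theory.*
2. *For every invariant open set $U\subseteq\beta X$, the inclusion of the geometric ideal into the ghostly ideal of $U$ induces an isomorphism in $K$-theory, both in $C^*_u(X)$ and in $C^*(X)$.*
3. *The maps $C^*_{u,\max}(X)\to C^*_u(X)$ and $C^*_{\max}(X)\to C^*(X)$ induce isomorphisms in $K$-theory.*

We do not treat the second question of [GLW], which concerns assembly maps with coefficients.

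Section 2 gives a criterion for $K$-amenability and some facts about sparse cuts. Section 3 verifies the criterion in four steps. Section 4 proves Theorem 1.1 and its corollaries.

## 2. $K$-amenability and sparse cuts

Throughout, $X$ is a metric space with $\sup_x|B(x,r)|<\infty$ for all $r$.

### 2.1. The coarse groupoid

The coarse groupoid $G=G(X)$ is the union of the closures in $\beta(X\times X)$ of the sets $\{d\le R\}$. Its unit space is $\beta X$.

It is *$K$-amenable* if $1\in KK_G(C(\beta X),C(\beta X))$ is represented by a cycle whose Hilbert module is weakly contained in the regular representation. Weak containment holds if the module has a dense set of sections with compactly supported matrix coefficients.

We use Tu's theorem that $K$-amenability implies condition (3) of Theorem 1.1 [Tu, §4]. It applies to $G(X)$ by the usual reduction. A cycle and a homotopy involve only countably many data, so they are defined over a second countable groupoid $G'$ with $G(X)=\beta X\rtimes G'$. One then writes $\mathcal A$ as an inductive limit of separable $G'$-algebras. See [STY, Lemma 3.3] and [WZ, Proposition 7.4].

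For a Hilbert space $\mathcal H$, the space $\ell^\infty(X,\mathcal H)$ is a Hilbert $C(\beta X)$-module on which $G$ acts by translation. A bounded family of operators on $\mathcal H$ of uniformly bounded rank defines a compact operator on this module.

### 2.2. A criterion for $K$-amenability

Let $\mathcal H$ be a graded Hilbert space with grading operator $\gamma$. A *cycle* is a self-adjoint unitary $J$ such that $k=J+\gamma$ has finite rank. Its *support* is the range of $k$. The support is $\gamma$-invariant, since $k^2=\gamma k+k\gamma$. An even unit vector $o$ gives the cycle $J_o=-\gamma+2|o\rangle\langle o|$.

**Definition 2.1.** A *localizing homotopy of type $(R,\varepsilon)$* is a family of cycles $(J_{x,t})_{x\in X,\,t\in[0,1]}$ on a separable graded Hilbert space such that:

- (H1) the supports have bounded dimension, and the paths $t\mapsto J_{x,t}$ are equicontinuous;
- (H2) $\|J_{x,t}-J_{y,t}\|\le\varepsilon$ whenever $d(x,y)\le R$;
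- (H3) $J_{x,0}=J_o$ for a fixed vector $o$;
- (H4) the supports of $J_{x,1}$ and $J_{y,1}$ are orthogonal once $d(x,y)$ exceeds some constant.

We need a product of cycles. The unitary $U=-\gamma J$ satisfies $\gamma U\gamma=U^*$. So $f\mapsto f(U)$ is a graded $*$-homomorphism from $\mathcal S=C_0(\mathbb T\setminus\{1\})\cong C_0(\mathbb R)$ to $\mathcal K(\mathcal H)$, and it determines $J$. The comultiplication $\Delta:\mathcal S\to\mathcal S\hat\otimes\mathcal S$ of [GH] gives an associative product $J*J'$ on $\mathcal H\hat\otimes\mathcal H'$. It has three properties.

- Its support lies in the tensor product of the two supports.
- The cycles $J_o$ act as units.
- It is uniformly continuous in $(J,J')$, with a universal modulus. This follows by approximating $\Delta(z-1)$ by sums of elementary tensors.

**Proposition 2.2.** *If $X$ has localizing homotopies of every type, then $G(X)$ is $K$-amenable.*

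*Proof.* Choose a localizing homotopy $J^n$ of type $(n,1/n)$ on $(\mathcal H_n,o_n)$ for each $n\ge1$. Put $\mathcal H=\hat\bigotimes_n(\mathcal H_n,o_n)\otimes\ell^2(\mathbb N)$, the last factor being even.

Let $\phi_n:[1,\infty)\to[0,1]$ be continuous, equal to $1$ on $[n-1,n+1]$ and zero outside $[n-2,n+2]$. Let $u\mapsto\alpha(u)$ be a continuous path of unit vectors in $\ell^2(\mathbb N)$, supported on $\{n,n+1\}$ for $u\in[n,n+1]$. Define
$$J_{x,t}(u)=\big(J^1_{x,t\phi_1(u)}*J^2_{x,t\phi_2(u)}*\cdots\big)*J_{\alpha(u)} .$$
At most four of the factors in brackets are not units.

Choose $u_0<u_1<\cdots\to\infty$ so close together that the projections $P_k=\frac12(1+J(u_k))$ satisfy $\sup_{x,t}\|P_{k+1}-P_k\|<1$, with this supremum tending to $0$. By (H2), for every $R$,
$$\sup_{t,\ d(x,y)\le R}\|P_{k,x,t}-P_{k,y,t}\|\to0\qquad(k\to\infty).\tag{2.1}$$

Put $q=\frac12(1-\gamma)$. By (H1), each $P_k-q$ is a compact operator on the module $C([0,1],\ell^\infty(X,\mathcal H))$. Fix a countable group of permutations of $X$ of bounded displacement, such that each set $\{d\le R\}$ is covered by finitely many of their graphs. Let $\mathcal E$ be the closed span of the ranges of all translates of the $P_k-q$ under this group. Then $\mathcal E$ is countably generated and invariant under $G$ and $\gamma$. All these translates restrict to compact operators on $\mathcal E$.

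On $\mathcal E\otimes\ell^2(\mathbb N_0)$, let $\mathsf S$ be the unilateral shift and $P=\bigoplus_kP_k$. Set
$$\mathcal T=P\mathsf SP+1-P,\qquad\mathcal T_0=q\mathsf S+1-q,\qquad F=\mathcal T^*\mathcal T_0 .$$
Modulo compact operators, $\mathcal T$ and $\mathcal T_0$ are isometries with the same range projection $1-q\otimes e_{00}$. Hence $F$ is unitary modulo compact operators. By (2.1), it differs from each of its translates by a compact operator. So $F$ defines a homotopy of $G$-equivariant Kasparov cycles.

At $t=0$, the module $\mathcal E$ is $C(\beta X)\otimes\mathcal H_0$, where $\mathcal H_0$ is spanned by the vectors $(\otimes_no_n)\otimes\alpha(u_k)$. There $\mathcal T_0=1$. The operator $\mathcal T$ is independent of $x$, and is the sum of an identity and a weighted shift whose nonzero weights tend to $1$ in modulus. Thus $F$ has index one and represents the unit.

At $t=1$, a generating section of $\mathcal E$ has finitely many nonzero components in the last tensor factor of $\mathcal H$. The $n$-th component is nonzero only if $\phi_n(u_k)=1$. Its value at $x$ then has its $n$-th tensor leg in the support of $J^n_{x',1}$, with $x'$ at bounded distance from $x$. By (H4), any two generating sections have a compactly supported matrix coefficient. ∎

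### 2.3. Sparse cuts

Let $\Sigma$ be a finite symmetric subset of a group acting on a space with a measure $\nu$. An *edge measure* for $\nu$ is a family $e=(e_s)_{s\in\Sigma}$ of measures with $e_s\le\nu$ and $s_*e_s=e_{s^{-1}}$. The largest one is $e^\nu_s=\nu\wedge s^{-1}_*\nu$. Write
$$e(A,B)=\sum_se_s(A\cap s^{-1}B)=e(B,A).$$
The *boundary* of a partition of $B$ is the sum of $e(A,B\setminus A)$ over its pieces $A$. All sets considered have finite measure.

**Lemma 2.3.** *Let $\theta\ge0$ and $h>0$. Suppose that every $B$ with $\nu(B)>\theta$ has a subset $A$ with $0<\nu(A)\le\nu(B)/2$ and $e(A,B\setminus A)\le h\nu(A)$.*

*Then every $B$ with $\nu(B)>2\theta$ splits into two parts $A$, $B\setminus A$ of measure at most $\frac34\nu(B)$, with $e(A,B\setminus A)\le h\nu(B)$. Hence, for every $k$, every $B$ has a finite partition with boundary at most $2kh\nu(B)$ and pieces of measure at most $\max\{(3/4)^k\nu(B),2\theta\}$.*

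*Proof.* Take $A\subseteq B$ maximal, up to null sets, subject to $\nu(A)\le\frac34\nu(B)$ and $e(A,B\setminus A)\le h\nu(A)$. If $\nu(A)<\frac14\nu(B)$, the hypothesis applied to $B\setminus A$ would enlarge $A$. The second assertion follows by iteration. ∎

**Lemma 2.4.** *Suppose that $X$ contains no expanders, and let $\Sigma$ consist of permutations of bounded displacement. For every $\delta>0$ there is $N$ with the following property.*

*For any finitely supported $\nu$ and any edge measure for $\nu$, every finite $B\subseteq X$ has a partition with boundary at most $\delta\nu(B)$, in which each piece has at most $N$ points or has measure at most $\delta\nu(B)$.*

*Proof.* For counting measure and its largest edge measure, the hypothesis of Lemma 2.3 holds for every $h$, with $\theta$ depending on $h$. This proves the assertion for counting measure.

In general, make the null points singletons. Cut the rest of $B$ into bands on which $\log\nu$ lies in an interval of length $\lambda=4|\Sigma|/\delta$, using a uniformly random offset. Two points $x,y$ are separated with probability at most $|\log(\nu(x)/\nu(y))|/\lambda$. Since
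$$\min(\nu(x),\nu(y))\,|\log(\nu(x)/\nu(y))|\le\nu(x)+\nu(y),$$
some offset gives boundary at most $\delta\nu(B)/2$. On each band the weights agree up to a factor $\exp\lambda$. Apply the counting case to each band with parameter $\frac12\delta\exp(-\lambda)$. ∎

**Remark 2.5.** A weak embedding of expanders is a sequence of uniformly Lipschitz maps from a bounded degree expander sequence to $X$, whose fibres have relative size tending to zero. Push forward the vertex counts, and the edge counts divided by the degree bound. A partition as in Lemma 2.4 would then contradict expansion. So $X$ admits such a weak embedding exactly when it contains expanders.

## 3. Random models and the Bott–Dirac construction

In this section $X$ contains no expanders. Fix $R>0$ and an integer $T\ge1$.

By edge colouring, there is a finite set $\Sigma_0$ of involutions of $X$, containing the identity, such that $d(x,y)\le R$ if and only if $y\in\Sigma_0x$. Let $\Gamma$ be the group it generates. Put $\Gamma_r=\Sigma_0^r$ and $\Sigma=\Gamma_{2T}$.

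### 3.1. Step 1. Random colourings

Let $p=(p_s)_{s\in\Sigma}$ be $[0,1]$-valued functions on a $\Gamma$-space. The *$p$-walk* $(z_n)$ jumps from $z$ to $sz$ with probability $p_s(z)/2|\Sigma|$, and otherwise stays at $z$.

If $e=p\nu$ is an edge measure, this walk is $\nu$-reversible. Its Markov operator then satisfies $0\le P\le1$ and
$$\sum_s\int|u\circ s-u|^2\,de_s=4|\Sigma|\,\langle(1-P)u,u\rangle .$$

For a colouring $\chi$ and integers $n,N$, define the *cost*
$$C_p(\chi)(z)=\sum_sp_s(z)\,1_{\chi(sz)\ne\chi(z)}+\mathbb P_z\big(\chi(z_n)=\chi(z),\ z_n\notin\Sigma^Nz\big).$$
A small cost means that a single step rarely changes the colour, while a long walk rarely ends far away with the same colour.

If $p^0\nu$ is an edge measure, couple the $p$-walk with the stationary $p^0$-walk. This gives
$$\Big|\int C_p(\chi)\,d\nu-\int C_{p^0}(\chi)\,d\nu\Big|\le(n+1)\sum_s\|p_s-p^0_s\|_{L^1(\nu)}.\tag{3.1}$$

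**Lemma 3.1.** *For every $\delta>0$ there are $N$, $n_0$ and a finite set of colours with the following property. Let $n\ge n_0$, let $\nu$ be a finitely supported probability measure on $X$, and let $p\nu$ be an edge measure. Then some colouring $\chi$ satisfies $\int C_p(\chi)\,d\nu\le6\delta$.*

*Proof.* Take $N$ from Lemma 2.4 with parameter $\delta/2$, and write $e=p\nu$.

Start with $V=\operatorname{supp}\nu$. Choose a nonempty $A\subseteq V$ of least measure with $e(A,V\setminus A)\le\delta\nu(A)$. Such sets exist, since $V$ is one. Partition $A$ by Lemma 2.4, remove it from $V$, and repeat. The resulting partition has boundary at most $5\delta/2$.

Split the pieces with at most $N$ points into their $\Sigma$-connected components. This costs nothing, and each such component lies in $\Sigma^Nx$ for each of its points $x$.

Let $B$ be any other piece, produced from $A\subseteq V$. Then $\nu(B)\le\delta\nu(A)/2$. By minimality of $A$, every set $D$ with $\nu(D)<\nu(A)$ satisfies
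$$e(D,X\setminus D)\ge e(D\cap V,V\setminus D)\ge\delta\nu(D\cap V).$$
Put $u=P^n1_B$ and $w=(u-\delta)_+^2$. The support of $w$ has measure at most $\nu(B)/\delta<\nu(A)$. Apply the last inequality to the superlevel sets of $w$, and use Cauchy–Schwarz and $\|(1-P)P^{2n}\|\le1/n$. We obtain
$$\delta\int_Vw\,d\nu\le\sum_s\int2u\,|u-u\circ s|\,de_s\le\frac{4|\Sigma|\,\nu(B)}{\sqrt n}.$$
Hence
$$\int_Bu\,d\nu\le\delta\nu(B)+\Big(\nu(B)\int_Vw\,d\nu\Big)^{1/2}\le2\delta\nu(B)$$
once $n\ge n_0(\delta)$. So the colouring by pieces has cost at most $9\delta/2$.

Finally, give each piece an independent uniform colour from a set of at least $1/\delta$ colours. This adds at most $\delta$ to the expected cost. ∎

From now on $N=N(\delta)$ is as in Lemma 3.1. For signs $\psi=(\psi_s)_{s\in\Sigma}$, where $\psi_s:X\to\{\pm1\}$, put
$$\Theta_p(\chi,\psi)(x)=C_p(\chi)(x)-(n+1)\sum_sp_s(x)\big(\psi_s(x)-\psi_{s^{-1}}(sx)\big).$$
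The integral of the last sum against a measure $\nu$ is
$$\sum_s\int\psi_s\,d\big(p_s\nu-s^{-1}_*(p_{s^{-1}}\nu)\big).$$
It is therefore at most $\operatorname{def}(p,\nu):=\sum_s\|p_s\nu-s^{-1}_*(p_{s^{-1}}\nu)\|$ in absolute value.

**Lemma 3.2.** *For every $\delta$, every $n\ge n_0(\delta)$ and every $p$ on $X$, there is a random pair $(\chi,\psi)$ with $\mathbb E\,\Theta_p(\chi,\psi)(x)\le6\delta$ for all $x\in X$. Its law can be chosen to be a Borel function of $p$.*

*Proof.* Let $\nu$ be a finitely supported probability measure. Define $p^0$ by $p^0_s\nu=p_s\nu\wedge s^{-1}_*(p_{s^{-1}}\nu)$. This is an edge measure, and $\sum_s\|p_s-p_s^0\|_{L^1(\nu)}\le\operatorname{def}(p,\nu)$.

Choose $\chi$ for $p^0$ by Lemma 3.1, and choose $\psi$ attaining $\operatorname{def}(p,\nu)$. By (3.1), $\int\Theta_p(\chi,\psi)\,d\nu\le6\delta$.

The minimax theorem now gives a suitable law for any finite set of points $x$. Compactness gives one for all $x$. The set of suitable laws is nonempty and compact, and has closed graph as a function of $p$. So it admits a Borel selection. ∎

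### 3.2. Step 2. A compact model and a finite model

For a probability space $\Omega$, let $\Gamma$ act on the first factor of $X\times\Omega$. A countable $\Gamma$-invariant Boolean algebra $\mathfrak B$ of measurable subsets has a compact metrizable Stone space $\mathcal Z$. There is an equivariant map $X\times\Omega\to\mathcal Z$. We identify sets in $\mathfrak B$ with clopen sets, and $\mathfrak B$-simple functions with locally constant functions.

**Proposition 3.3.** *For every $\eta>0$ there are a standard probability space $\Omega$, an algebra $\mathfrak B$ as above, and a closed set $Z\subseteq\mathcal Z$ such that:*

*(a) for every $m$, the algebra $\mathfrak B$ contains a finite partition into sets $X_i\times\Omega$, with each $X_i$ being $m$-separated;*

*(b) for every $x$, the image of $(x,\omega)$ lies in $Z$ with probability at least $1-\eta$;*

*(c) for every finite atomless measure $\mu$ on $Z$ and every $\theta>0$, there are clopen sets $A_1,\dots,A_k\subseteq\mathcal Z$ with $\Sigma A_i\cap A_j=\emptyset$ for $i\neq j$, with $\mu(A_j)\le\theta$, and with $\mu(\mathcal Z\setminus\bigcup_jA_j)\le\theta$.*

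*Proof.* **Construction.** Begin with $\Omega$ a point. Let $\mathfrak B$ be the invariant algebra generated by partitions as in (a) and by the fixed point sets of the elements of $\Gamma$.

Given $(\Omega,\mathfrak B)$, consider all triples $(\delta,n,p)$ in which $1/\delta\in\mathbb N$, $n\ge n_0(\delta)$, and $p$ is $\mathfrak B$-simple with rational values. For each triple, adjoin to $\Omega$ a sequence of pairs $(\chi_i,\psi_i)$. Conditionally on the old coordinates $\omega$, these are independent, with the law given by Lemma 3.2 for $p(\cdot,\omega)$. Adjoin their level sets, and the translates of these, to $\mathfrak B$. Repeat this countably many times.

In the limit, every triple for the final algebra has been treated. Enumerate the triples. For the $j$-th one, Chebyshev's inequality gives $M_j$ such that the set
$$\mathcal C_j=\Big\{\frac1{M_j}\sum_{i\le M_j}\Theta_p(\chi_i,\psi_i)\le7\delta\Big\}\in\mathfrak B$$
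contains $(x,\omega)$ with probability at least $1-2^{-j}\eta$, for every $x$. Let $Z=\bigcap_j\mathcal C_j\subseteq\mathcal Z$. Then (a) and (b) hold.

An element of $\Gamma$ acts trivially on the clopen set corresponding to its fixed point set. Therefore the continuous extension of $C_p(\chi_i)$ dominates the cost computed from the action on $\mathcal Z$.

**No atomless measure is expanding.** Suppose that an atomless probability measure $\mu$ on $Z$ satisfies $e^\mu(A,A^c)\ge h\mu(A)$ whenever $\mu(A)\le\frac12$, where $0<h\le1$. Take $\delta\le h/100$ with $1/\delta\in\mathbb N$, and write $e^\mu=p^0\mu$.

The $p^0$-walk is ergodic and $P\ge0$. So $P^n$ converges strongly to the projection onto the constants. Since $\mu$ is atomless, $\mathcal Z$ has a finite clopen partition $\{U_l\}$ with $\mu(\Sigma^NU_l)\le\frac14$. For the stationary walk,
$$\limsup_n\mathbb P(z_n\in\Sigma^Nz_0)\le\sum_l\mu(U_l)\,\mu(\Sigma^NU_l)\le\tfrac14 .$$
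Fix $n\ge n_0(\delta)$ for which this probability is less than $\frac12$.

Choose a locally constant rational $p$ with $\sum_s\|p_s-p^0_s\|_{L^1(\mu)}\le\delta/(3n+3)$. Then $\operatorname{def}(p,\mu)\le2\delta/(3n+3)$. Integrate the inequality defining the set $\mathcal C_j$ for $(\delta,n,p)$, and use (3.1). This gives a colouring $\chi$ with
$$\int C_{p^0}(\chi)\,d\mu\le8\delta .$$

By expansion, the colour classes of measure at most $\frac12$ have total measure at most $8\delta/h\le0.08$. So one class has measure at least $0.92$, and $\mathbb P(\chi(z_n)=\chi(z_0))\ge0.84$. On the other hand, this probability is less than $\frac12+8\delta\le0.58$. This is a contradiction.

**Proof of (c).** Apply the last result to the normalized restrictions of $\mu$. It shows that the hypothesis of Lemma 2.3 holds for $(\mu,e^\mu)$, with threshold $0$ and every $h$. So $Z$ has a finite Borel partition whose boundary and pieces are as small as we wish.

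For $s\in\Sigma$, let $D_s$ be the set of $z\in Z$ such that $sz$ lies in another piece. By the Hahn decomposition, $D_s=D'_s\sqcup D''_s$ with $e^\mu_s(D_s)=\mu(D'_s)+\mu(sD''_s)$. Delete all the sets $D'_s$ and $sD''_s$. The measure lost is at most the boundary, and no $s\in\Sigma$ now joins different pieces. Approximate the remaining pieces from inside by compact sets, and take sufficiently small clopen neighbourhoods of these. ∎

We now pass to a finite quotient. An *$R$-component* of a subset of $X$ is a connected component for the relation $d\le R$.

**Proposition 3.4.** *For every $\eta>0$ there exist:*

- *a standard probability space $\Omega$, a finite set $Y$ and a measurable map $c:X\times\Omega\to Y$;*
- *subsets $Y_{\rm bad}$ and $W_i$ $(i\in I)$ of $Y$, with $I$ finite, and a number $S$;*
- *smooth compactly supported functions $\vartheta_i$ on $\mathbb R^Y$ with $\sum_i\vartheta_i^2\le1$;*
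- *a smooth family $Q_u$ $(u\in\mathbb R^Y)$ of positive definite quadratic forms on $\mathbb R^Y$, constant outside a compact set,*

*with the following properties.*

*(i) $Q_u(\delta_{c(x,\omega)}-\delta_{c(y,\omega)})\le16/T^2$ whenever $d(x,y)\le R$.*

*(ii) $1-\sum_{i:\,a\in W_i}\vartheta_i(u)^2\le4\,Q_u(u-\delta_a)^{1/2}$ for all $u$ and all $a\notin Y_{\rm bad}$.*

*(iii) $\mathbb P(c(x,\cdot)\in Y_{\rm bad})\le\eta$ for all $x$.*

*(iv) Every $R$-component of $\{x:c(x,\omega)\in W_i\}$ has diameter at most $S$.*

*Proof.* Apply Proposition 3.3 with $\eta/|\Gamma_T|$. For a clopen set $A$, put
$$\beta_A(z)=\max\{0,\,1-\operatorname{dist}(z,A)/T\},\qquad \operatorname{dist}(z,A)=\inf\{r:z\in\Gamma_rA\}.$$
This function is locally constant and changes by at most $1/T$ under $\Sigma_0$.

Let $v$ be a real signed measure on $\mathcal Z$. Let $\mu$ be the atomless part of $|v|$ restricted to $Z$, and put $\theta=1/20$. Choose finitely many atoms and a clopen set $A''\subseteq\mathcal Z\setminus Z$ which together carry all but $\theta$ of $|v|-\mu$.

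Say there are $l$ chosen atoms. Take the partition in (a) with $m>l(2T+1)R$, and let $A'$ be the union of the cells containing these atoms. Any $l+1$ points of $A'$ connected by steps of length at most $(2T+1)R$ would include two points of one cell at distance less than $m$. This is impossible, so the $R$-components of $\Gamma_TA'$ are uniformly bounded.

Take $A_1,\dots,A_k$ from (c), and define
$$\beta=\beta_{A'\cup A''},\qquad f_j=(1-\beta)\beta_{A_j},\qquad f_*=\sum_jf_j,\qquad f=(1,\beta,f_*,f_1,\dots,f_k).$$
The functions $\beta_{A_j}$ have disjoint supports, and no element of $\Sigma_0$ joins two of these supports. Hence $|f(sz)-f(z)|\le3/T$ for $s\in\Sigma_0$, in the Euclidean norm. By construction,
$$|v(1-\beta-f_*)|\le2\theta,\qquad|v(f_j)|\le3\theta .$$

Suppose that $\beta(z)=0$, and choose $j$ with $f_*(z)=f_j(z)$. Then
$$1=[1-v(1)]+[v(\beta)]+[v(f_*)-f_*(z)]+[f_j(z)-v(f_j)]+v(1-\beta-f_*)+v(f_j).$$
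Up to sign, the four brackets are coordinates of $f(z)-v(f)$. Their sum is at least $3/4$, so $|f(z)-v(f)|\ge3/8$. Consequently
$$|f(z)-v'(f)|>\tfrac14\qquad\text{for all }z\notin\Gamma_TA'\cup\Gamma_TA''\tag{3.2}$$
and all $v'$ in a weak$^*$ neighbourhood of $v$.

Finitely many of these neighbourhoods cover the ball $\{\|v\|\le2T\}$. Let $Y$ be a finite clopen partition of $\mathcal Z$ through which all the corresponding $f$, $\Gamma_TA'$ and $\Gamma_TA''$ factor. Let $c$ be the induced map, and let $Y_{\rm bad}$ be the union of these sets $\Gamma_TA''$. Property (iii) follows from (b).

Regard each $f$ as a linear map on $\mathbb R^Y$. We claim that every $u\in\mathbb R^Y$ has a neighbourhood and a pair $(f,W)$ such that
$$|f(u'-\delta_a)|>\tfrac14\qquad\text{for all }u'\text{ in the neighbourhood and all }a\notin W\cup Y_{\rm bad}.$$
If $\|u\|_1\le2T$, lift $u$ to a measure of the same norm, and use (3.2) with $W=\Gamma_TA'$. If $\|u\|_1>2T$, take $f=\operatorname{sign}(u)/T$ and $W=\emptyset$.

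Choose finitely many smooth functions $\vartheta_i$ with compact supports in such neighbourhoods, with associated pairs $(f^{(i)},W_i)$. Arrange that $\sum\vartheta_i^2\le1$, with equality on the Euclidean ball of radius $T+1$. Put
$$Q_u(w)=T^{-2}|w|^2+\sum_i\vartheta_i(u)^2\,|f^{(i)}(w)|^2 .$$
Properties (i) and (iv) are immediate.

Let $r\in[0,1]$ be the left side of (ii). If $|u|\le T+1$, then $Q_u(u-\delta_a)\ge r/16$. Otherwise $Q_u(u-\delta_a)\ge1$. In both cases (ii) follows, since $r\le\sqrt r$. ∎

### 3.3. Step 3. The Bott field

Fix $0<\rho\le1$ and assume $T\ge1/\rho$. Apply Proposition 3.4 with $\eta=\rho/2$.

Rescale the inner product of $\mathbb R^Y$ so that $Q_u(w)=\langle g(u)w,w\rangle$ with $\tau^2\le g(u)\le1$, for some $0<\tau<1$. Let $\kappa$ be the common norm of the vectors $\delta_a$. Put
$$\mathcal V=L^2(\Omega;\mathbb R^Y),\qquad b_x(\omega)=\delta_{c(x,\omega)} .$$

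Let $V_x^r\subseteq\mathcal V$ consist of the functions measurable with respect to the variables $c(z,\cdot)$, $z\in\Gamma_rx$. Let $E_x^r$ be the conditional expectation onto $V_x^r$. The dimension of $V_x^r$ is bounded independently of $x$.

If $d(x,y)\le R$, then $V_y^r\subseteq V_x^{r+1}$. Write $E_x^{(k,l]}$ for the average of the $E_x^r$ over $k<r\le l$. Interlacing gives
$$\|E_x^{(k,l]}-E_y^{(k,l]}\|\le1/(l-k)\qquad(d(x,y)\le R).\tag{3.3}$$

Let $M$ and $L$ be parameters to be chosen. Put $E_x=E_x^{(0,L]}$ and $E'_x=E_x^{(L,2L]}$, so that $E_xE'_x=E_x$. For $v\in\mathcal V$, let $\mathsf G_x(v)$ be multiplication by $g((E_xv)(\omega))$. Define
$$\mathsf H_x(v)=E_x(1-\mathsf G_x(v))E_x,\qquad\mathsf A_x(v)=(1-\mathsf H_x(v))^{1/2},\qquad\mathsf B_x(v)=1-\mathsf A_x(v).$$

The operator $\mathsf H_x(v)$ has norm at most $1-\tau^2$ on every $L^p(\Omega;\mathbb R^Y)$, $1\le p\le\infty$. The binomial series therefore gives $\|\mathsf B\|\le1-\tau$ and $\|\mathsf A^{-1}\|\le1/\tau$ on all these spaces. Telescoping the powers in the series gives, for bounded $w$,
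$$\|(\mathsf B_x(v)-\mathsf B_y(v'))w\|\le C\|w\|_\infty\big(\|E_x-E_y\|+\|E_xv-E_yv'\|\big).\tag{3.4}$$
Here $C$ depends only on $g$. Norms without a subscript are $L^2$-norms.

Let $\pi(u)=\lambda(u)u$, where $\lambda:\mathbb R^Y\to[0,1]$ is smooth, compactly supported, and equal to $1$ for $|u|\le M$. Applying $\pi$ pointwise, define
$$\Psi_x(v)=v-\mathsf B_x(v)\,\pi(E'_xv)-\mathsf A_x(v)\,b_x,\qquad\Psi_{x,t}(v)=(1-t)v+t\Psi_x(v).$$

Finally let $\mathcal W=L^2(\Omega)\otimes\mathbb C^I\otimes\ell^2(X)$, and fix an enumeration of $X$. When $c(x,\omega)\in W_i$, let $r_i(x,\omega)$ be the first point of the $R$-component of $x$ in $\{z:c(z,\omega)\in W_i\}$. Define $\zeta_x(v)\in\mathcal W$ by
$$\zeta_x(v)(\omega,i)=\begin{cases}\vartheta_i\big((E_xv)(\omega)\big)\,\delta_{r_i(x,\omega)},&c(x,\omega)\in W_i,\\0,&\text{otherwise.}\end{cases}$$
This vector has norm at most $1$, and its last tensor leg is supported in $B(x,S)$.

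**Lemma 3.5.** *For suitable $M$ and $L$, the following hold for all $v,t$ and all $x,y$ with $d(x,y)\le R$.*

1. *The vector $\Psi_x(v)-v$ lies in $V_x^{2L}$ and is a smooth function of $E_x^{2L}v$, with Lipschitz constant bounded independently of $x$. Moreover $\|\Psi_{x,t}(v)\|\ge\tau\|v\|-\kappa$.*
2. *$\|\Psi_{x,t}(v)-\Psi_{y,t}(v)\|\le\frac5T\big(1+\|\Psi_{x,t}(v)\|\big)$.*
3. *$1-\|\zeta_x(v)\|^2\le4\|\Psi_x(v)\|+\rho$.*
4. *$\|\zeta_x(v)-\zeta_y(v)\|^2\le C_0(\|\Psi_x(v)\|+\rho)$, where $C_0$ is an absolute constant.*

*Proof.* Assertion (1) follows from the definitions, from (3.4), and from $\|\mathsf B\|\le1-\tau$.

We next choose $M$ to obtain (3). We may assume $\|\Psi_x(v)\|\le1$, so that $\|v\|\le(1+\kappa)/\tau$. Put $v''=E'_xv-\pi(E'_xv)$. Then $\|v''\|_{L^1}\le\|v\|^2/M$. Since $\mathsf BE'_x=\mathsf B$, we have
$$v-b_x=\mathsf A^{-1}\Psi_x(v)-\mathsf A^{-1}\mathsf Bv''.$$
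Apply $\mathsf G^{1/2}E_x$ to this identity. We have $E_xb_x=b_x$, and $\mathsf G^{1/2}E_x\mathsf A^{-1}$ is an $L^2$-contraction because $E_x\mathsf GE_x\le\mathsf A^2$. Hence
$$\int_\Omega Q_{E_xv}(E_xv-b_x)^{1/2}\,d\mathbb P\le\|\Psi_x(v)\|+\frac{(1+\kappa)^2}{\tau^3M}.$$
Choose $M$ so that the last term is at most $\rho/8$. Then (3) follows from Proposition 3.4(ii) and (iii). This choice does not depend on $L$.

For (2), note that $E_x$ fixes $b_x-b_y$. By Proposition 3.4(i),
$$\|\mathsf A_x(v)(b_x-b_y)\|^2=\int_\Omega Q_{E_xv}(b_x-b_y)\,d\mathbb P\le16/T^2 .$$
The functions $\pi(E'_yv)$ and $b_y$ are bounded. So (3.3) and (3.4) bound the remaining terms of $\Psi_x(v)-\Psi_y(v)$ by $C'(1+\|v\|)/L$, with $C'$ independent of $L$. By (1), this is at most $(1+\|\Psi_{x,t}(v)\|)/T$ for large $L$.

For (4), let $\zeta'$ be defined like $\zeta_y(v)$, but with $E_xv$ in place of $E_yv$. For large $L$,
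$$\|\zeta'-\zeta_y(v)\|\le C'\|v\|/L\le\rho\,(1+\|\Psi_x(v)\|).$$
The vectors $\zeta_x(v)$ and $\zeta'$ agree at each $(\omega,i)$ for which $c(x,\omega)$ and $c(y,\omega)$ both lie in $W_i$. Therefore
$$\|\zeta_x(v)-\zeta'\|^2\le(1-\|\zeta_x(v)\|^2)+(1-\|\zeta'\|^2).$$
Now apply (3) at $x$ and at $y$, together with (2) and $1/T\le\rho$. ∎

### 3.4. Step 4. The Bott–Dirac operator

**Theorem 3.6.** *If $X$ contains no expanders, then it has localizing homotopies of every type $(R,\varepsilon)$.*

*Proof.* We choose $\rho$ small in terms of $\varepsilon$, and then $T$ large in terms of $\rho$ and $\varepsilon$. The conditions imposed on them below involve only universal constants. We then carry out Steps 1–3.

**The Fock space.** Let $\mathcal F(\mathcal V)=\operatorname{Sym}(\mathcal V_{\mathbb C})\otimes\Lambda(\mathcal V_{\mathbb C})$, graded by exterior degree, with vacuum vector $o$. Fix a parameter $\hbar>0$, to be chosen shortly.

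In an orthonormal basis of $\mathcal V$, let $\mathsf a_j$ be the bosonic annihilation operators and $\mathsf e_j$ the exterior multiplications. For a bounded symmetric operator $\alpha$ on $\mathcal V$, put
$$D_\alpha=\sqrt{2\hbar}\sum_{j,k}\alpha_{jk}(\mathsf a_j\mathsf e_k+\mathsf a_j^*\mathsf e_k^*).$$
This is linear in $\alpha$. The commutation relations give $D_\alpha^2=2\hbar\,d\Gamma(\alpha^2)$, where $d\Gamma$ denotes second quantization on both factors.

For finite-dimensional $V\subseteq\mathcal V$ we have $\mathcal F(\mathcal V)=\mathcal F(V)\hat\otimes\mathcal F(V^\perp)$. We identify $\mathcal F(V)$ with $L^2(V;\Lambda V_{\mathbb C})$ so that $\mathsf a_j=(v_j+\hbar\partial_j)/\sqrt{2\hbar}$. On this space,
$$D_1=\hbar\sum_j(\mathsf e_j-\mathsf e_j^*)\partial_j+\operatorname{cl}(v),\qquad\operatorname{cl}(v)=\sum_jv_j(\mathsf e_j+\mathsf e_j^*).$$

For $V=V_x^{2L+1}$ and $d(x,y)\le R$, the field $\Psi_{y,t}$ preserves $V$. Let $D^V_{y,t}$ be $D_1$ with $\operatorname{cl}(v)$ replaced by $\operatorname{cl}(\Psi_{y,t}(v))$. This Dirac–Schrödinger operator is essentially self-adjoint on Schwartz functions. By Lemma 3.5(1),
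$$(D^V_{y,t})^2\ge-\hbar^2\Delta+\|\Psi_{y,t}(v)\|^2-C_1\hbar .\tag{3.5}$$
The constant $C_1$ depends only on the uniform bounds for $\dim V$ and for the Lipschitz constants. Choose $\hbar$ with $C_1\hbar\le\rho^2$.

Next choose $K>1$ with $2\hbar K^2>1$, and an integer $L'\ge TK$. Put
$$\alpha_x=K-(K-1)E_x^{(2L+2,\;2L+2+L']},\qquad D_{x,t}=D_{\alpha_x}+\operatorname{cl}(\Psi_{x,t}(v)-v).$$
Then $\alpha_x\ge1$. It equals $1$ on $V_x^{2L+3}$, and it equals $K$ on the orthogonal complement of $V_x^{2L+2+L'}$. For $d(x,y)\le R$ we have $\|\alpha_x-\alpha_y\|\le1/T$ by (3.3). With the same $V=V_x^{2L+1}$ as above,
$$D_{y,t}=D^V_{y,t}\hat\otimes1+1\hat\otimes D_{\alpha_y|V^\perp},$$
and the two summands anticommute. The estimates below are made on the common core spanned by Schwartz functions tensored with finite-particle vectors.

**Uniform estimates.** First, the spectral subspace of $D_{x,t}$ for $[-1,1]$ has bounded dimension. On $\mathcal F(V)$ this follows from (3.5) and Lemma 3.5(1), by comparison with a fixed harmonic oscillator in bounded dimension. On $\mathcal F(V^\perp)$, a state in this subspace has at most $1/2\hbar$ particles, all of them in $V_x^{2L+2+L'}$.

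Second, (3.5) gives
$$\int\|\Psi_{x,t}(v)\|^2\,|\xi(v)|^2\,dv\le\|D_{x,t}\xi\|^2+\rho^2\|\xi\|^2 .\tag{3.6}$$
On $\mathcal F(V^\perp)$ we also have $D_{\alpha_x-\alpha_y}^2\le T^{-2}D_{\alpha_x}^2$. Together with Lemma 3.5(2), these yield
$$\|(D_{x,t}-D_{y,t})\xi\|\le\frac{10}T\big(\|\xi\|+\|D_{x,t}\xi\|\big)\qquad(d(x,y)\le R).\tag{3.7}$$

Third, $\|\Psi_x(v)-v\|\le\|v\|+\kappa$. So (3.6) and Lemma 3.5(1) show that $\partial_tD_{x,t}$ is bounded relative to $D_{x,t}$, uniformly in $x$ and $t$.

**The cycles.** Fix a continuous odd function $\varphi:\mathbb R\to[-\pi,\pi]$ equal to $\pi$ on $[1,\infty)$. For an odd self-adjoint operator $D$, put
$$J(D)=\gamma\cos\varphi(D/\rho)+\sin\varphi(D/\rho).$$
This is a self-adjoint unitary, and $J(D)+\gamma$ is supported in the spectral subspace of $D$ for $[-\rho,\rho]$. It is a uniformly norm-continuous function of $(D/\rho+i)^{-1}$, with a universal modulus.

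By (3.7), these resolvents differ by at most $20/(T\rho)$ for $D_{x,t}$ and $D_{y,t}$. So the cycles $J(D_{x,t})$ satisfy (H1), and they satisfy (H2) with an arbitrarily small constant once $T\rho$ is large.

At $t=0$ we have $D_{x,0}=D_{\alpha_x}$. Its kernel is $\mathbb Co$, and the rest of its spectrum has modulus at least $\sqrt{2\hbar}$. Moreover $\|(D_{x,0}-D_{y,0})\xi\|\le\|D_{x,0}\xi\|/T$. The path $J(\lambda D_{x,0})$, for $1\le\lambda\le1+\rho/\sqrt{2\hbar}$, therefore joins $J(D_{x,0})$ to $J_o$ and satisfies (H1) and (H2).

**Localization.** Work on $\mathcal H=\mathcal F(\mathcal V)\otimes(\mathbb C\oplus\mathcal W)$, with the second factor even. Extend the preceding cycles by $-\gamma$ on $\mathcal F(\mathcal V)\otimes\mathcal W$. Put $k_x=J(D_{x,1})+\gamma$. Define even contractions $\mathsf Z_{x,t}:\mathcal F(\mathcal V)\to\mathcal H$ by
$$(\mathsf Z_{x,t}\xi)(v)=\xi(v)\otimes\Big(\cos\tfrac{\pi t}2\ \oplus\ \sin\tfrac{\pi t}2\;\zeta_x(v)\Big).$$
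Let $\xi$ be a unit vector in the range of $k_x$. By (3.6) and Lemma 3.5(3) and (4),
$$\langle(1-\mathsf Z_{x,t}^*\mathsf Z_{x,t})\xi,\xi\rangle\le7\rho,\qquad\|(\mathsf Z_{x,t}-\mathsf Z_{y,t})\xi\|^2\le3C_0\rho\quad(d(x,y)\le R).$$

Set $J'_{x,t}=-\gamma+\mathsf Z_{x,t}k_x\mathsf Z_{x,t}^*$. Since $k_x^2=\gamma k_x+k_x\gamma$ and $\|k_x\|\le2$,
$$\|J_{x,t}'^{\,2}-1\|=\|\mathsf Z_{x,t}k_x(\mathsf Z_{x,t}^*\mathsf Z_{x,t}-1)k_x\mathsf Z_{x,t}^*\|\le28\rho,$$
$$\|J'_{x,t}-J'_{y,t}\|\le\|k_x-k_y\|+4\sqrt{3C_0\rho}.$$
For small $\rho$ and large $T\rho$, the operators $\operatorname{sign}(J'_{x,t})$ are therefore cycles satisfying (H1) and (H2). Their supports lie in $\mathsf Z_{x,t}(\operatorname{ran}k_x)$.

At $t=0$ they equal $J(D_{x,1})$. At $t=1$ their supports lie in
$$\mathcal F(\mathcal V)\otimes L^2(\Omega)\otimes\mathbb C^I\otimes\ell^2(B(x,S)),$$
so (H4) holds. Concatenating the three paths, starting from $J_o$, proves the theorem. ∎

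## 4. Applications to ghostly ideals and maximal Roe algebras

We first record a standard consequence of condition (3) of Theorem 1.1.

**Lemma 4.1.** *If condition (3) holds, then the inclusion in Corollary 1.3(1) induces an isomorphism in $K$-theory.*

*Proof.* The maximal crossed product is exact. Map the short exact sequence of maximal crossed products of $\mathcal I$, $\mathcal A$ and $\mathcal A/\mathcal I$ to
$$0\to\ker\to\mathcal A\rtimes_rG\to(\mathcal A/\mathcal I)\rtimes_rG\to0 .$$
By condition (3) and the five lemma, $\mathcal I\rtimes_{\max}G\to\ker$ induces an isomorphism. This map factors through $\mathcal I\rtimes_{\max}G\to\mathcal I\rtimes_rG$, which also induces an isomorphism. ∎

*Proof of Theorem 1.1.* Theorem 3.6 and Proposition 2.2 give (1)⇒(2). The implication (2)⇒(3) is Tu's theorem. For (3)⇒(1) we use the ghost projection of [HLS].

Suppose that $X$ contains expanders $B_n$ with constants $(R,h)$. For every finite $F\subseteq X$, the set $X\setminus F$ contains arbitrarily large $(R,h/8)$-expanders. Otherwise, the argument of Lemma 2.3, applied to the count of pairs at distance at most $R$, would split $B_n\setminus F$ into two parts, each of relative size at least $\frac14$, joined by at most $h|B_n|/8$ pairs. For large $n$ this contradicts the expansion of $B_n$.

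We may therefore assume that the $B_n$ are disjoint and that the distance from $B_n$ to all the others tends to infinity. Put $X'=\bigcup_nB_n$.

By the uniform spectral gap, the projection $p$ onto the functions constant on each $B_n$ belongs to $C^*_u(X')$. It is a ghost. Taking ranks on the blocks defines a homomorphism
$$K_0(C^*_u(X'))\to\prod\mathbb Z\Big/\bigoplus\mathbb Z .$$
It vanishes on the classes of compact operators and sends $[p]$ to $(1,1,\dots)$. So $K_0(\mathcal K)$ does not map onto $K_0$ of the ghost ideal of $C^*_u(X')$.

Let $U\subseteq\beta X$ be the invariant open set generated by $X'$. Take $\mathcal A=C_0(U)$ and $\mathcal I=C_0(X)$. The projection $1_{X'}$ is full in $\mathcal A\rtimes_rG$. It cuts the inclusion of Lemma 4.1 down to the inclusion of $\mathcal K$ into the ghost ideal of $C^*_u(X')$. Full corners have the same $K$-theory, so Lemma 4.1 shows that condition (3) fails. ∎

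*Proof of Corollary 1.2.* By Matoušek's inequality [Ma], uniformly Lipschitz maps from a sequence of expanders to $L^p$ have bounded average distance between image points. By bounded geometry, the proportion of pairs in $B_n$ at distance at most $r$ tends to zero for each $r$. Hence a space that contains expanders cannot coarsely embed into $L^p$, and Theorem 1.1 applies. ∎

*Proof of Corollary 1.3.* Part (1) follows from Theorem 1.1 and Lemma 4.1.

Take $\mathcal A=\ell^\infty(X)$ or $\mathcal A=\ell^\infty(X,\mathcal K)$. The reduced crossed product is then $C^*_u(X)$ or $C^*(X)$ [STY], and the maximal crossed product is the corresponding maximal algebra. This gives part (3).

For $\mathcal I=C_0(U)\mathcal A$, the two ideals in part (1) are the geometric and ghostly ideals of $U$ [WZ, WFZ]. This gives part (2). ∎
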